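# The $q$-PushASEP with arbitrary initial data: self-duality and convergence to the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $q$-PushASEP, which contains the $q$-TASEP and the $q$-PushTASEP, is known to be exactly solvable for the step initial condition. We prove a self-duality which expresses the law of a particle, for every initial condition, through the process started from the step. We then show that for all $q\in(0,1)$, all jump rates and all densities, the process with general initial data converges to the KPZ fixed point, jointly at finitely many positions and times. Under a monotone coupling of all initial conditions, the joint limit is the directed landscape.

## 1. Introduction and main results

### 1.1. Definition of the process

Fix $q\in(0,1)$, rates $\mathsf R,\mathsf L\ge0$ with $\mathsf R+\mathsf L>0$, and speeds $a_n>0$. The $q$-PushASEP of Corwin and Petrov [CP] is a system of particles $x_n>x_{n+1}$ on $\mathbb Z$. We use the coordinates
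$$y_n=-(x_n+n),\qquad \mathrm{gap}_n=y_n-y_{n-1}.$$
A *configuration* is a nondecreasing sequence $y_n\in\mathbb Z\cup\{-\infty\}$, $n\in\mathbb Z$, which has a first finite entry. The *step* configuration has $y_n=0$ for $n\ge1$ and $y_n=-\infty$ otherwise.

Each label $n$ carries two independent Poisson clocks. Each ring of a clock has an independent mark $\xi\in\mathbb Z_{\ge0}$ with $\mathbb P(\xi\ge k)=q^k$.

* (*Right rings*, rate $\mathsf Ra_n$.) If $\mathrm{gap}_n>\xi$, then $y_n$ decreases by one.
* (*Left rings*, rate $\mathsf La_n^{-1}$.) Every $y_m$ with $m\ge n$ and $y_m\le y_n+\xi$ increases by one.

A right ring succeeds with probability $1-q^{\mathrm{gap}_n}$. In a left ring, a moving particle $m-1$ pushes particle $m$ with probability $q^{\mathrm{gap}_m}$. So this is the process of [CP], and using the same clocks and marks couples all initial conditions. The cases $\mathsf L=0$ and $\mathsf R=0$ are the $q$-TASEP and the $q$-PushTASEP.

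### 1.2. Relation to earlier work

The main theorem of [CP] is a nested contour integral for $\mathbb E\prod_iq^{-y_{n_i}(\tau)}$ under the step initial condition. For $\mathsf L>0$ these moments do not determine the law. Matveev and Petrov [MP] proved the Fredholm determinant formula conjectured in [CP] for a single particle. Vető [Ve] deduced Tracy–Widom fluctuations when the parameter $\theta$ of §1.4 is close enough to $1$. For the $q$-TASEP, one-point limits are known for step [FV, Ba] and stationary [IS] initial data.

These limit theorems concern one particle, one time and special initial data. Convergence to the KPZ fixed point [MQR] was proved by Virág [Vi] for the O'Connell–Yor polymer and the KPZ equation, and by Aggarwal, Corwin and Hegde [ACH1, ACH2] for ASEP and the stochastic six-vertex model. Vető [Ve] raised the question of whether Virág's method applies to the models considered here. To our knowledge, even convergence to the Airy$_2$ process has been open for the $q$-TASEP with fixed $q>0$.

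### 1.3. Self-duality and moments

Consider $N$ particles $y_1\le\dots\le y_N$. Given $V\in\mathbb Z_{\ge0}^N$, the *sweep* with input $V$ applies $V_1$ left rings at label $1$, then $V_2$ at label $2$, and so on, all with fresh marks.

For a second configuration $y'_1\le\dots\le y_N'$ put
$$z_n=y'_{N+1-n},\qquad V_n=z_n-z_{n+1}\quad(n<N),\qquad V_N=0 .\tag{1.1}$$
Let $y\circledast y'$ be $z_N$ plus the last coordinate of $y$ after this sweep. This random variable is a $q$-deformation of $\max_n(y_n+z_n)$, see Lemma 2.2.

**Theorem 1.1.** *Let $y(\tau)$ and $y'(\tau)$ be $q$-PushASEPs with speeds $(a_1,\dots,a_N)$ and $(a_N,\dots,a_1)$ and arbitrary deterministic initial conditions. Then*
$$y(\tau)\circledast y'(0)\overset{d}{=}y(0)\circledast y'(\tau).$$
*In particular, if $y'$ starts from the step, then $y_N(\tau)\overset d=y(0)\circledast y'(\tau)$.*

One consequence is that the moment formula of [CP] for a single particle extends to every initial condition. For $0\le d\le\min(g,e)$ set
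$$w(d\mid g,e)=q^{(g-d)(e-d)}\frac{(q;q)_g(q;q)_e}{(q;q)_d(q;q)_{g-d}(q;q)_{e-d}},$$
and set $w=0$ otherwise.

**Corollary 1.2.** *With $y'$ started from the step, for every $y(0)$ and $k\ge1$,*
$$\mathbb E\,q^{-ky_N(\tau)}=q^{-ky_N(0)}\sum_{\eta_1+\dots+\eta_N=k}\ \prod_{m=2}^Nw\big(\eta_m\mid \mathrm{gap}_m(0),\eta_1+\dots+\eta_m\big)\ \mathbb E\prod_{m=1}^Nq^{-\eta_my'_{N+1-m}(\tau)} .$$
*Each expectation on the right is a nested contour integral of [CP, Theorem 1.2].*

### 1.4. Scaling limit

Now let $a_n\equiv1$. The $q$-geometric law $\mathrm{qGeo}(z)$ gives mass $(z;q)_\infty z^k/(q;q)_k$ to $k\ge 0$. Its first three cumulants are
$$\rho(z)=\sum_{j\ge0}\frac{zq^j}{1-zq^j},\qquad \sigma^2(z)=z\partial_z\rho(z),\qquad\chi(z)=z\partial_z\sigma^2(z).$$
Fix $\theta\in(0,1)$ and write $\rho,\sigma^2,\chi$ for the values at $\theta$. The mean gap $\rho$ can be any positive number. Put
$$\kappa=\frac{\mathsf R\theta+\mathsf L/\theta}{\sigma^2},\qquad J=\frac{\mathsf L}{\theta}-\mathsf R\theta,\qquad v=\kappa\rho+J,\qquad \gamma=\frac{\kappa\chi+J}2 .$$
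We have $\gamma>0$ because $\chi>\sigma^2$. Our large parameter is the height scale $H$. Set
$$A=2H^2/\sigma^2,\qquad n_t=\lfloor\kappa H^3t/\gamma\rfloor,\qquad\tau_t=n_t/\kappa .$$

Call $f:\mathbb R\to[-\infty,\infty)$ *admissible* if $f\not\equiv-\infty$, $f=-\infty$ near $-\infty$, and $f(x)\le C(1+|x|)$. Such a function defines the configuration
$$y^f_n=\Big\lceil\sup_{Ax\le n}\big(Hf(x)+\rho Ax\big)\Big\rceil .$$
Conversely, a configuration $y$ is recovered by taking $f(n/A)=(y_n-\rho n)/H$ and $f=-\infty$ off $A^{-1}\mathbb Z$. The narrow wedge $\delta_x$, equal to $0$ at $x$ and to $-\infty$ elsewhere, gives a shifted step.

Start the process at time $\tau_s$ from $y_{n_s+n}=y_n^f$, and define
$$h_{s,t}(x;f)=H^{-1}\Big(y_{n_t+\lfloor Ax\rfloor}(\tau_t)-\rho Ax-v(\tau_t-\tau_s)\Big).$$
We say that $f_H\to f$ *in the hypograph sense* if:

* (a) $\limsup f_H(x_H)\le f(x)$ whenever $x_H\to x$;
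* (b) for every $x$ there are $x_H\to x$ with $f_H(x_H)\to f(x)$.

Let $\mathcal L(x',s;x,t)$ be the directed landscape [DOV].

**Theorem 1.3.** *For $j=1,\dots,m$ let $s_j<t_j$ and $x_j\in\mathbb R$. Let $f_{j,H}$ be admissible, with $C$ independent of $H$, and suppose that $f_{j,H}\to f_j\not\equiv-\infty$ in the hypograph sense. Then, under the coupling of §1.1, as $H\to\infty$,*
$$\Big(h_{s_j,t_j}(x_j;f_{j,H})\Big)_{j\le m}\ \Longrightarrow\ \Big(\sup_{x'\in\mathbb R}\big[f_j(x')+\mathcal L(x',s_j;x_j,t_j)\big]\Big)_{j\le m}.$$

With one initial condition, the limit is the KPZ fixed point [MQR, NQR]. Narrow wedges give the Airy$_2$ process, the Airy sheet and $\mathcal L$ itself. The first particle may be arbitrarily far away, so flat data are included. Random data independent of the clocks, such as two-sided random walks, follow by conditioning. The convergence is that of finite-dimensional distributions; we do not prove uniformity in $x$.

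### 1.5. Strategy of the proof

The starting idea is Virág's [Vi]. Baik–Ben Arous–Péché (BBP) statistics determine the KPZ fixed point, because signed mixtures of Brownian last passage profiles can approximate general initial data. His argument uses that a polymer depends linearly on its initial data, which fails here.

We use the signed mixtures only for a lower bound, for which monotonicity suffices. Averaging over Brownian initial data turns this bound into an equality. Theorem 1.1 exchanges initial data with test functions, which gives access to narrow wedges and to two-sided data. The characterization theorem of Dauvergne and Zhang [DZ] then identifies the joint limit.

Theorem 1.1 plays the role that color-position symmetry [BB] plays for ASEP. We prove it using ranks of random matrices on Ferrers boards over finite fields. Such ranks were studied by Haglund [Ha]; see [KT] for another link between finite fields and $q$-Whittaker functions.

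### 1.6. Outline

Section 2 proves Theorem 1.1 and Corollary 1.2. Section 3 establishes BBP asymptotics for all parameters, and a tail bound. Section 4 treats Brownian initial data, and Section 5 proves Theorem 1.3. Appendix A contains the two statements about Brownian last passage that we need.

## 2. Self-duality

### 2.1. Monotonicity and sweeps

**Lemma 2.1.** *Rings preserve the coordinatewise order and commute with adding an integer to all coordinates. The evolution of $y_n$ involves only labels $\le n$.*

*Proof.* Only the first claim needs an argument. Let $y\le y'$. Since all moves have size one, it suffices to consider a coordinate at which $y$ and $y'$ agree. If $y_n=y_n'$, then $\mathrm{gap}_n\ge\mathrm{gap}_n'$, so a right ring that lowers $y'_n$ also lowers $y_n$. If $y_m=y_m'$ and a left ring at $n$ raises $y_m$, then $y_m'\le y_n+\xi\le y_n'+\xi$, so it also raises $y'_m$. ∎

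It follows that $h_{s,t}(x;f)$ is nondecreasing in $f$, and that for $s<r<t$,
$$h_{s,t}(x;f+c)=h_{s,t}(x;f)+c+O(1/H),\qquad g\le h_{s,r}(\cdot;f)\ \Rightarrow\ h_{r,t}(\cdot;g)\le h_{s,t}(\cdot;f)+1/H.\tag{2.1}$$

**Lemma 2.2.** *Let $\hat y$ be the result of a sweep. There are random variables $\Xi_n\ge0$ with $\mathbb P(\Xi_n>\ell\mid y,V)\le C_qq^{\ell/2}$ such that*
$$\max_{m\le n}(y_m+V_m+\dots+V_n)\le\hat y_n\le\max_{m\le n}(y_m+\Xi_m+V_m+\dots+V_n).$$
*In particular, $\max_n(y_n+z_n)\le y\circledast y'\le\max_n(y_n+\Xi_n+z_n)$.*

*Proof.* Particle $n-1$ makes all its moves before the rings at $n$. Each of these moves either pushes particle $n$, with probability $q^{\mathrm{gap}_n}$, or reduces $\mathrm{gap}_n$ by one. Once the gap is zero it stays zero during these moves. Let $\Xi_n$ count the pushes received while the gap is positive. Then
$$\max(y_n,\hat y_{n-1})+V_n\le\hat y_n\le\max(y_n+\Xi_n,\hat y_{n-1})+V_n,$$
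and we iterate. The number of pushes received at gap $j$ is dominated by a geometric variable of ratio $q^j$. Hence $\mathbb E\,q^{-\Xi_n/2}\le\prod_{j\ge1}\frac{1-q^j}{1-q^{j-1/2}}=:C_q<\infty$. ∎

### 2.2. Ranks of random matrices

For fixed $y,y'$, each probability $\mathbb P(y\circledast y'=r)$ is a polynomial in $q$. A polynomial identity among these probabilities can therefore be checked at $q=1/p$ with $p$ prime. We assume $q=1/p$ in this subsection.

In the notation (1.1), form a matrix $M$ over $\mathbb F_p$ as follows. Row block $n$ has $\mathrm{gap}_n$ rows, for $2\le n\le N$. Column block $m$ has $V_m$ columns, for $1\le m\le N-1$. The entries in block $(n,m)$ are independent and uniform if $m<n$, and zero otherwise. Let $T(y,z)$ be the law of
$$y_N+z_1-\operatorname{rank}M .$$
Transposition shows that $T$ is symmetric under $y\leftrightarrow y'$.

**Lemma 2.3.** *Let $j$ be the last label moved by a left ring at $i$ applied to $y$. Then*
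$$T(y,z+\mathbf 1_{[1,i]})=\mathbb E\,T(y+\mathbf 1_{[1,j]},z).\tag{2.2}$$
*Moreover, $y\circledast y'$ has law $T(y,z)$.*

*Proof.* Adding $\mathbf 1_{[1,i]}$ to $z$ raises $z_1$ by one and adds a column supported on the row blocks $n>i$. Let $j+1$ be the first block in which this column is nonzero, with $j=N$ if the column vanishes. Then $\mathbb P(j\ge m)=q^{y_m-y_i}$ for $m\ge i$, so $j$ has the stated law.

If $j=N$, the rank is unchanged, which agrees with (2.2). Otherwise use a row of block $j+1$ to clear the rest of the new column. This adds multiples of that row to rows with at least the same support, so the law of the other columns is preserved. The rank is thus one plus the rank of a matrix of the original kind with $\mathrm{gap}_{j+1}$ reduced by one. This proves (2.2).

Now remove all columns by (2.2), in the order $i=1,2,\dots$. Adding $\mathbf 1_{[1,j]}$ differs from a left ring at $i$ only in the coordinates below $i$. These affect neither the later steps nor the last coordinate. At the end $z$ is constant and the matrix is empty, which gives the second claim. ∎

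### 2.3. Proofs of Theorem 1.1 and Corollary 1.2

*Proof of Theorem 1.1.* We show that a ring at label $i$ of $y$ has the same averaged effect on $T$ as a ring of the same type at label $N+1-i$ of $y'$. This is a polynomial identity, so we may take $q=1/p$. The case $N=1$ is trivial.

*Left rings.* Apply (2.2) with $y-\mathbf 1_{[1,i-1]}$ in place of $y$. It shows that $\mathbb E\,T(y+\mathbf 1_{[i,j]},z)$ is the law
$$T(y+\mathbf 1_{[i,N]},\,z+\mathbf 1_{[1,i]})$$
shifted by $-1$. This expression is symmetric under $y\leftrightarrow y'$, $i\leftrightarrow N+1-i$.

*Right rings.* Write $T=T(y,z)$, and let $e_i$ be the $i$th unit vector. We need
$$(1-q^{\mathrm{gap}_i})\big[T(y-e_i,z)-T\big]=(1-q^{V_i})\big[T(y,z-e_i)-T\big],\tag{2.3}$$
where now $q^{\mathrm{gap}_1}=q^{V_N}=0$.

Let $1<i<N$. If $\mathrm{gap}_i=0$ or $V_i=0$, both sides vanish. Otherwise let $T^\circ$ be defined like $T$, with the zero block $(i,i)$ replaced by a fixed matrix of rank one. Its choice is irrelevant, by invariance under $GL_{\mathrm{gap}_i}\times GL_{V_i}$. Passing to $y-e_i$ fills one row of the block $(i,i)$ with uniform entries, and passing to $z-e_i$ fills one column. So both sides of (2.3) equal $(1-q^{\mathrm{gap}_i})(1-q^{V_i})(T^\circ-T)$.

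For $i=1$, passing to $y-e_1$ adds a row supported on column block $1$. This row vanishes with probability $q^{V_1}$. Otherwise it contributes one to the rank and eliminates a column of block $1$. Thus $T(y-e_1,z)=q^{V_1}T+(1-q^{V_1})T(y,z-e_1)$, which is (2.3). The case $i=N$ follows by transposition.

Multiplying by the rates and summing, we see that the generators acting on $y$ and on $y'$ agree on the law of $y\circledast y'$. They are bounded and commute with each other, so their semigroups agree on it too. Finally, $y\circledast y'=y_N$ when $y'$ is the step. ∎

*Proof of Corollary 1.2.* For $q=1/p$, the quantity $\mathbb E\,q^{k\operatorname{rank}M}$ is the probability that $UM=0$, where $U$ is an independent uniform matrix with $k$ rows. Let $d_m$ be the rank of the part of $U$ that multiplies the row blocks $n>m$. Given $U$, the probability that $UM=0$ is $\prod_mq^{d_mV_m}$.

Put $d_0=k$ and $\eta_m=d_{m-1}-d_m$. Then $kz_1-\sum_md_mV_m=\sum_m\eta_mz_m$. For $m\ge2$, given $d_m,\dots,d_N$, the variable $\eta_m$ is the rank of a uniform $(k-d_m)\times\mathrm{gap}_m$ matrix. Its law is $w(\cdot\mid\mathrm{gap}_m,k-d_m)$, and $k-d_m=\eta_1+\dots+\eta_m$. Therefore
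$$\mathbb E\,q^{-k(y\circledast y')}=q^{-ky_N}\sum_\eta\prod_{m\ge2}w(\eta_m\mid\mathrm{gap}_m,\eta_1+\dots+\eta_m)\prod_mq^{-\eta_mz_m}.$$
This is an identity of Laurent polynomials in $q$, so it holds for all $q$. Now apply Theorem 1.1. ∎

## 3. Asymptotics for the step initial condition

From now on $a_n\equiv1$, except in §3.3. A *$\beta$-sweep* is a sweep with independent $\mathrm{qGeo}(\beta)$ inputs.

For $t>0$, $x\in\mathbb R$ and $\mathbf b\in\mathbb R^k$, let $\mathrm{BBP}(t,x,\mathbf b)$ be the law with distribution function $\det(I-\mathsf K_\infty)_{L^2(r,\infty)}$, where
$$\mathsf K_\infty(r,r')=\frac1{(2\pi \mathbf i)^2}\iint\frac{e^{-tu^3/3-xu^2+ru}}{e^{-tu'^3/3-xu'^2+r'u'}}\prod_{j=1}^k\frac{u'-b_j}{u-b_j}\,\frac{du\,du'}{u'-u}.$$
Both contours are oriented upwards. The $u$-contour has asymptotic directions $e^{\pm2\pi\mathbf i/3}$ and passes to the right of all $b_j$. The $u'$-contour has directions $e^{\pm\pi\mathbf i/3}$ and lies to the right of the $u$-contour. This is an affine image of the law from [BBP]. For $k=0$ it is the law of $t^{1/3}\mathrm{TW}-x^2/t$, where TW is GUE Tracy–Widom.

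**Proposition 3.1.** *Suppose that $\gamma\tau/H^3\to t$, $(N-\kappa\tau)/A\to x$ and $\beta_j=\theta e^{(b_j+o(1))/H}$ for $j\le k$. Start from the step, apply some of the $\beta_j$-sweeps, run the $q$-PushASEP for time $\tau$, and apply the remaining sweeps. Then, with $m_0=\rho N+J\tau$,*
$$(y_N-m_0)/H\Longrightarrow\mathrm{BBP}(t,x,\mathbf b).$$

### 3.1. Reduction to a Fredholm determinant

We use the discrete time $q$-PushTASEPs of [MP]. In a $\beta$-sweep, if particle $n-1$ moves $c$ times and the initial gap is $g$, then particle $n$ is pushed $s$ times with probability $q^{gs}(q^g;q^{-1})_{c-s}\binom cs_{q^{-1}}$. So a $\beta$-sweep is one step of the geometric $q$-PushTASEP.

In a *Bernoulli step* with parameter $\omega$, the coordinates are updated in increasing order of labels. The coordinate $y_n$ increases by one with probability $(\omega+q^{\mathrm{gap}_n})/(1+\omega)$ if $y_{n-1}$ has just increased, and with probability $\omega/(1+\omega)$ otherwise. Gaps are measured before the step.

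We need two known results. Put $\varphi(s)=1/(-q^s;q)_\infty$, which increases from $0$ to $1$.

**(A)** [MP, §§5–6] Start from the step and apply $\beta_j$-sweeps and Bernoulli steps with parameters $\omega_i$, in any order. Then $y_N$ has the law of $\mu_1$ under the $q$-Whittaker measure proportional to $P_\mu(1^N)Q_\mu(\varrho)$. The specialization $\varrho$ has usual parameters $\beta_j$ and dual parameters $\omega_i$.

**(B)** [IMS, Theorem 1.3 and Proposition 2.3], see also [Bo]. For this measure,
$$\mathbb E\,\varphi(r-\mu_1)=\mathbb E\prod_{i\ge1}\frac1{1+q^{r-p_i}},\qquad p_i=\lambda_i-i+1 .\tag{3.1}$$
Here $\lambda$ has the Schur measure whose first specialization consists of $N$ copies of $(1,q,q^2,\dots)$. The second has usual parameters $\beta_jq^l$, $l\ge0$, and dual parameters $\omega_i$.

In [IMS] the right side of (3.1) is written as a Fredholm determinant with Okounkov's kernel (3.2) below, and there are no dual parameters. After clearing the normalizing constants, (3.1) is an identity of power series whose homogeneous terms are symmetric functions of the $\beta_j$. It may therefore be specialized at $\varrho$, where all the series converge absolutely.

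By [Ok], for small $\omega_i$ the points $p_i$ form a determinantal process with kernel
$$\mathsf K(m,m')=\frac1{(2\pi\mathbf i)^2}\oint dz\int dw\ \frac{G(z)z^{m-1}}{G(w)w^{m'}}\frac1{w-z},\qquad G(z)=\frac{(z;q)_\infty^N\prod_i(1+\omega_i/z)}{\prod_j(\beta_j/z;q)_\infty},\tag{3.2}$$
on circles $\max_j\beta_j<|z|<|w|<1$. In the sector $|\arg w|\ge\pi/4$, the function $1/(w;q)_\infty$ decays faster than any power. We may thus open the $w$-circle into two rays with directions $e^{\pm\pi\mathbf i/4}$, leaving from the same point of $(0,1)$. With this contour the correlation functions and (3.2) are both analytic in $\omega_i>0$, so the formula holds for all $\omega_i>0$.

As in [MP], we approximate continuous time by Bernoulli steps. Let $\varepsilon=\tau/M$, and repeat the following $M$ times:

* a Bernoulli step with $\omega=\mathsf L\varepsilon$;
* a Bernoulli step with $\omega=1/(\mathsf R\varepsilon)$, followed by subtracting $1$ from all coordinates.

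A step whose rate is zero is omitted. One round has transition matrix $I+\varepsilon\mathcal G+O(\varepsilon^2)$, where $\mathcal G$ is the generator of the $N$-particle $q$-PushASEP. The scheme therefore converges to this process as $M\to\infty$.

Shift the $p_i$ in the same way as the particles. The Bernoulli factors of $G$ become $(1+\mathsf L\varepsilon/z)^M(1+\mathsf R\varepsilon z)^M$, and they have modulus at least one on the $w$-contour. By dominated convergence and Hadamard's inequality, $\mathbb P(p_1\le r)$ tends to $D(r)=\det(I-\mathsf K)_{\ell^2(\mathbb Z_{>r})}$, where now
$$G(z)=(z;q)_\infty^N\,e^{\tau(\mathsf Rz+\mathsf L/z)}\prod_j(\beta_j/z;q)_\infty^{-1}.$$

The $p_i$ are distinct integers, so the product in (3.1) lies between $\varphi(r-p_1)$ and $(1+q^{r-p_1})^{-1}$. Using (3.1) at $r\pm\ell$ and letting $M\to\infty$, we obtain
$$D(r-2\ell)-\epsilon_\ell\le\mathbb P(y_N\le r)\le D(r+2\ell)+\epsilon_\ell ,\tag{3.3}$$
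where $\epsilon_\ell$ depends only on $q$ and $\ell$, and $\epsilon_\ell\to0$ as $\ell\to\infty$.

### 3.2. Steepest descent

Define
$$\Phi(z)=\kappa\log(z;q)_\infty+\mathsf Rz+\mathsf L/z+v\log z,\qquad\Psi(z)=\log(z;q)_\infty+\rho\log z,$$
and $S=\tau\Phi+(N-\kappa\tau)\Psi$. Then $G(z)z^{m_0}=e^{S(z)}/\prod_j(\beta_j/z;q)_\infty$. Taylor expansion gives $\Phi(\theta e^s)-\Phi(\theta)=-\gamma s^3/3+O(s^4)$. For small $\eta>0$ and $|u|\le2\eta H$ it also gives
$$S(\theta e^{u/H})-S(\theta)=-(t+o(1))u^3/3-(x+o(1))u^2+O(|u|^4/H).\tag{3.4}$$

The next lemma provides contours with no restriction on the parameters.

**Lemma 3.2.**

1. *For $r\le\theta$, the function $\operatorname{Re}\Phi(re^{\mathbf i\phi})$ is nonincreasing in $\phi\in[0,\pi]$.*
2. *The open set $\mathcal O=\{w:\operatorname{Im}w>0,\ |w|>\theta,\ \operatorname{Re}\Phi(w)>\Phi(\theta)\}$ is connected.*
3. *On the ray $\arg w=\pi/4$, for large $|w|$, we have $\operatorname{Re}\Phi(w)\ge c\,(\log|w|+|\operatorname{Re}\Psi(w)|)$ with $c>0$.*

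*Proof.* We have
$$\operatorname{Re}\Phi(re^{\mathbf i\phi})=\frac\kappa2\sum_{j\ge0}\log(1-2rq^j\cos\phi+r^2q^{2j})+(\mathsf Rr+\mathsf L/r)\cos\phi+v\log r,$$
which is a concave function of $\cos\phi$. For $r<1$ its derivative at $\cos\phi=1$ is $\mathsf Rr+\mathsf L/r-\kappa\sigma^2(r)$. This is nonnegative for $r\le\theta$, because $\sigma^2(r)/r$ is increasing. This proves (1).

Since $\operatorname{Re}\Phi$ is subharmonic, $\max_{|w|=r}\operatorname{Re}\Phi$ is convex in $\log r$. It equals $\Phi(\theta)$ at $r=\theta$ by (1). It is larger for $r$ slightly above $\theta$, by the cubic expansion. Hence it is larger for all $r>\theta$. By concavity in $\cos\phi$, the set $\mathcal O$ meets each circle $|w|=r>\theta$ in a nonempty arc. An open set with this property is connected, which proves (2).

On the ray, $-C\le\log|(w;q)_\infty|\le C\log^2|w|$ for large $|w|$. If $\mathsf R>0$, the term $\mathsf Rw$ dominates. If $\mathsf R=0$, then $\kappa$ and $v$ are both positive. In either case (3) follows. ∎

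*Proof of Proposition 3.1.* Let $b_*=\max(0,b_1,\dots,b_k)$. We describe the upper halves of the contours; the lower halves are their reflections. Near $\theta$ take $z=\theta e^{u/H}$ and $w=\theta e^{u'/H}$, with
$$u=b_*+1+se^{2\pi\mathbf i/3},\qquad u'=b_*+2+se^{\pi\mathbf i/3},\qquad0\le s\le\eta H.$$
Join the endpoints to $\theta\exp(\eta e^{2\pi\mathbf i/3})$ and $\theta\exp(\eta e^{\pi\mathbf i/3})$ by segments of length $O(1/H)$. Continue $z$ along a circle centered at $0$ to the negative axis. Continue $w$ along a fixed polygonal path in $\mathcal O$ to a distant point of the ray $\arg w=\pi/4$, and then along this ray. Lemma 3.2 shows that this is possible, and no pole is crossed.

Write $m=m_0+Hr$ and $m'=m_0+Hr'$, with $r,r'\ge r_0$. On the local parts, (3.4) bounds $|e^{S(z)-S(w)}|$ by $Ce^{-c|u|^3-c|u'|^3}$ if $\eta$ is small. There the ratio $\prod_j(\beta_j/w;q)_\infty/(\beta_j/z;q)_\infty$ is $O((1+|u'|)^k)$ and converges to $\prod_j(u'-b_j)/(u-b_j)$.

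On the remaining parts, Lemma 3.2 and $N-\kappa\tau=O(H^2)$ give
$$\operatorname{Re}(S(z)-S(\theta))\le-cH^3,\qquad\operatorname{Re}(S(w)-S(\theta))\ge cH^3\big(1+\log|w/\theta|\big).$$
These parts are negligible. Finally, $|z|\le\theta e^{(b_*+1)/H}$ and $|w|\ge\theta e^{(b_*+2)/H}$ on the whole contours. Consequently
$$H\theta^{m'-m}\mathsf K(m,m')\to\mathsf K_\infty(r,r'),\qquad H\theta^{m'-m}|\mathsf K(m,m')|\le Ce^{(b_*+1)r-(b_*+2)r'} .$$
By Hadamard's inequality and dominated convergence, $D(m_0+Hr_0)\to\det(I-\mathsf K_\infty)_{L^2(r_0,\infty)}$. The limit is continuous in $r_0$, so (3.3) with $\ell=\sqrt H$ completes the proof. ∎

The case $k=0$ shows that if $x_H\to x$ and $x_H'\to x'$, then
$$h_{s,t}(x_H;\delta_{x'_H})\Longrightarrow(t-s)^{1/3}\mathrm{TW}-\frac{(x-x')^2}{t-s}.\tag{3.5}$$

### 3.3. A tail bound

**Lemma 3.3.** *For all $K,t>0$ and $x_0\in\mathbb R$, the variables $\sup_{x\ge0}\big(h_{0,t}(x;\delta_{x_0})+Kx\big)$ are bounded above in probability as $H\to\infty$.*

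The proof uses an exponential identity of the kind known for last passage percolation [EJS].

*Proof.* Relabel and shift so that the process $y$ starts from the step. Let $N$ be the label corresponding to $x=0$, and let $\tau=\tau_t$. We work with $N'>N$ particles; all bounds will be uniform in $N'$.

Put $\alpha=\theta e^{-K/H}$ and $\beta=\theta e^{-(K+1)/H}$. Let $Y$ be the $q$-PushASEP with $a_1=\alpha$ and all other speeds equal to $1$. Start it from $Y_1=0$ with independent $\mathrm{qGeo}(\beta)$ gaps, and call their joint law $\pi$. The process $Y$ has more left rings and fewer right rings than $y$, so we can couple them with $Y\ge y$.

We claim that the measure $\mathfrak m(Y)=(\beta/\alpha)^{Y_1}\pi(\mathrm{gaps})$ is a left eigenvector of the generator, with eigenvalue
$$\Lambda=\mathsf R(\beta-\alpha)+\mathsf L(1/\beta-1/\alpha).$$
To check this, divide all incoming flows at $Y$ by $\mathfrak m(Y)$.

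* Right rings at $n<N'$ bring in $\mathsf R(1-q^{\mathrm{gap}_{n+1}})$, and those at $N'$ bring in $\mathsf R\beta$. The outgoing rate is $\mathsf R\alpha+\mathsf R\sum_{n\ge2}(1-q^{\mathrm{gap}_n})$.
* Left rings that move exactly the labels $i,\dots,j$ bring in $\mathsf L(1-q^{\mathrm{gap}_i})q^{Y_j-Y_i}$, where $q^{\mathrm{gap}_1}=0$, with an extra factor $1/\beta$ if $j=N'$. The sum over $i$ telescopes, so the total is $\mathsf L(N'-1)+\mathsf L/\beta$. The outgoing rate is $\mathsf L(N'-1)+\mathsf L/\alpha$.

This proves the claim. Now use translation invariance to fix the final value of $Y_N$ instead of the initial value of $Y_1$. For any event $B$ depending on the gaps with labels $>N$ at time $\tau$, we get
$$\mathbb E\big[(\alpha/\beta)^{Y_N(\tau)}\mathbf 1_B\big]=e^{\Lambda\tau}\sum_{Y:\,Y_N=0}\mathfrak m(Y)\mathbf 1_B=e^{\Lambda\tau}\Big(\frac{(\beta;q)_\infty}{(\alpha;q)_\infty}\Big)^{N-1}\pi(B).$$
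Put $Z=(Y_N(\tau)-m_0)/H$. Since $S(\beta)-S(\alpha)=O(1)$ by (3.4), it follows that
$$\mathbb E[e^Z\mathbf 1_B]\le C\pi(B).$$
In particular $Z$ is bounded above in probability. It is bounded below in probability by $Y\ge y$ and Proposition 3.1. Moreover, $\mathbb P(B)\le\mathbb P(Z<-M)+Ce^M\pi(B)$ for every $M$.

Under $\pi$, the sequence $(Y_{N+n}-Y_N-\rho n)/H+Kn/A$ is a random walk whose steps have mean $(-K-2+o(1))/A$ and variance $(2+o(1))/A$. Its supremum is therefore tight under $\pi$, and by the last inequality also under $\mathbb P$. Adding $Z$ gives the lemma. ∎

## 4. Brownian initial data

We use the following properties of $\mathcal L$ from [DOV]. It is continuous, and its law is invariant under translations and KPZ scaling. Its one-point law is the right side of (3.5). The fields $\mathcal L(x',0;x,t)$ and $\mathcal L(-x,0;-x',t)$ have the same law. For fixed $t$ there is a random constant $C$ such that
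$$\mathcal L(x',0;x,t)\le-(x-x')^2/t+C\log^2(2+|x|+|x'|).\tag{4.1}$$

All arguments below are unaffected if $n_t$ is changed by $O(1)$. Statements about $h_{0,t}$ therefore apply to $h_{s,s+t}$ as well.

### 4.1. Test functions

For admissible $f,g$ set
$$X_t(f,g)=\sup_x\big[h_{0,t}(-x;f)+g(x)\big],\qquad\mathcal X_t(f,g)=\sup_{x',x}\big[f(x')+\mathcal L(x',0;-x,t)+g(x)\big].$$
Both are nondecreasing in $f$ and $g$. If $y(\tau)$ starts from $y^f$, then
$$HX_t(f,g)=\max_n\big(y_n(\tau_t)+y^g_{n_t-n}\big)-v\tau_t+O(1).\tag{4.2}$$
For fixed $f,g$, only $O(H^3)$ labels contribute. By Lemma 2.2, replacing the maximum by $\circledast$ changes it by $O_{\mathbb P}(\log H)$. Theorem 1.1 and the symmetry of $\circledast$ and of $\mathcal L$ now give
$$X_t(f,g)+o_{\mathbb P}(1)\overset d=X_t(g,f)+o_{\mathbb P}(1),\qquad\mathcal X_t(f,g)\overset d=\mathcal X_t(g,f).\tag{4.3}$$

We use two classes of functions.

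* $\mathcal C$ consists of the functions which, for some $a$, equal $-\infty$ on $(-\infty,a)$ and are continuous on $[a,\infty)$, with $|f(x)|\le C(1+|x|)$ there.
* $\mathcal N$ consists of the functions that are finite on a nonempty finite set and equal to $-\infty$ elsewhere.

### 4.2. Edge processes

Let $B_1,\dots,B_k$ be independent Brownian motions with variance $2$ and drifts $2b_1,\dots,2b_k$. Following [Vi], the *edge process* with parameters $(a,c,\mathbf b)$ is
$$F(x)=c+\max_{a=x_0\le\dots\le x_k=x}\sum_{j=1}^k\big(B_j(x_j)-B_j(x_{j-1})\big),\qquad x\ge a,$$
with $F=-\infty$ on $(-\infty,a)$. It belongs to $\mathcal C$ almost surely. Random arguments of $X_t$ and $\mathcal X_t$ are always taken independent of each other and of the dynamics.

The next two lemmas are essentially due to Virág [Vi]. We prove them in Appendix A in the form needed here.

**Lemma 4.1.** *If $F,F'$ are edge processes with parameters $(a,c,\mathbf b)$ and $(a',c',\mathbf b')$, then $\mathcal X_t(F,F')-c-c'$ has law $\mathrm{BBP}(t,-a-a',\mathbf b\cup\mathbf b')$.*

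**Lemma 4.2.** *Let $f\in\mathcal C$ be finite on $[a,\infty)$, let $D\subset(a,\infty)$ be finite, and let $\eta>0$. There is a random function $Y\in\mathcal C$ such that:*

1. *its law is $\int\mathrm{Law}(F^\lambda)\,\mu(d\lambda)$ for some edge processes $F^\lambda$ and a finite signed measure $\mu$;*
2. *with probability at least $1-\eta$, we have $Y\le f+\eta$ everywhere and $Y\ge f-\eta$ on $D$.*

**Proposition 4.3.** *For edge processes $F,F'$ we have $X_t(F,F')\Rightarrow\mathcal X_t(F,F')$. The same holds for random functions whose laws are signed mixtures as in Lemma 4.2(1).*

*Proof.* Choose $\beta_j$ with $\rho(\beta_j)=\rho+2b_jH/A$. Then $\beta_j=\theta e^{(b_j+o(1))/H}$ and $\sigma^2(\beta_j)=\sigma^2+O(1/H)$. By Skorokhod embedding, the inputs of a $\beta_j$-sweep can be coupled with $B_j$ so that
$$\max_{n\le CH^3}\Big|V_1+\dots+V_n-\rho n-H\big(B_j(a+n/A)-B_j(a)\big)\Big|=o_{\mathbb P}(H).\tag{4.4}$$
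Indeed, the embedding times deviate from their means by $O_{\mathbb P}(H^{3/2})$, which costs $O_{\mathbb P}(H^{3/4}\log H)$. The mismatch of the variances costs $O_{\mathbb P}(H^{1/2})$. Note that (4.4) covers all the labels that contribute to (4.2).

Apply these sweeps to the step placed at label $\lceil Aa\rceil$ and height $\lceil Hc+\rho Aa\rceil$. By Lemma 2.2 and (4.4), the result is uniformly within $o_{\mathbb P}(H)$ of $HF(n/A)+\rho n$. The result is nondecreasing, so it is also uniformly within $o_{\mathbb P}(H)$ of $y^F$. By Lemma 2.1 this bound persists up to time $\tau_t$.

Next apply the sweeps corresponding to $\mathbf b'$, in reverse order, and read the coordinate with label $n_t-\lceil Aa'\rceil$. Use Lemma 2.2 again, and use (4.4) for the inputs read backwards from this label. Up to $o_{\mathbb P}(H)$, this coordinate equals
$$\max_n\big(y_n(\tau_t)+y^{F'}_{n_t-n}\big)-Hc'-\rho Aa' .$$
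The number $N$ of labels involved satisfies $(N-\kappa\tau_t)/A\to-a-a'$. The first claim now follows from (4.2), Proposition 3.1 and Lemma 4.1. The second follows by bounded convergence under the two signed measures. ∎

## 5. Convergence to the directed landscape

For random variables $X$ depending on $H$ and a fixed random variable $\mathcal X$, write
$$X\gtrsim\mathcal X\ \text{ if }\ \liminf\mathbb P(X>r)\ge\mathbb P(\mathcal X>r),\qquad X\lesssim\mathcal X\ \text{ if }\ \limsup\mathbb P(X\ge r)\le\mathbb P(\mathcal X\ge r),$$
in both cases for all $r$. Together these two relations mean convergence in law.

### 5.1. Continuous data on a half-line

**Proposition 5.1.** *If $f,g\in\mathcal C$, then $X_t(f,g)\Rightarrow\mathcal X_t(f,g)$.*

*Proof. Lower bound.* Let $f^\circ,g^\circ\in\mathcal N$ be the restrictions of $f,g$ to finite sets $D,D'$, and take $Y,Y'$ from Lemma 4.2. Monotonicity and Proposition 4.3 give
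$$\liminf\mathbb P(X_t(f,g)>r)\ge\mathbb P(\mathcal X_t(Y,Y')>r+3\eta)-2\eta\ge\mathbb P(\mathcal X_t(f^\circ,g^\circ)>r+5\eta)-4\eta .$$
Let $\eta\to0$, and then let $D,D'$ increase to dense sets. We obtain $X_t(f,g)\gtrsim\mathcal X_t(f,g)$.

*Upper bound.* Fix a bounded continuous nondecreasing function $\psi$. Put $u_H(f,g)=\mathbb E\,\psi(X_t(f,g))$ and $u(f,g)=\mathbb E\,\psi(\mathcal X_t(f,g))$. Let $F,F'$ be edge processes with $k=1$, that is, Brownian motions. The lower bound gives $\liminf u_H(F,F')\ge u(F,F')$ almost surely. Proposition 4.3 gives $\mathbb E\,u_H(F,F')\to\mathbb E\,u(F,F')$. These two facts imply
$$\mathbb E\,|u_H(F,F')-u(F,F')|\to0.\tag{5.1}$$

Suppose that $f$ is finite on $[a,\infty)$, with $|f|\le C(1+|x|)$ there. For $\eta\in(0,1)$ and large $T$, define $f^+=f+2\eta$ on $(-\infty,T]$ and $f^+(x)=(3C+3)(1+x)$ for $x>T$. Start $F$ from $f(a)+\eta$ at $a$, with drift $2C+2$. By the support theorem and the law of large numbers, the event $f\le F\le f^+$ has positive probability. Define $g^+$ and $F'$ in the same way.

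Let $E$ be the intersection of the two events. By monotonicity and (5.1),
$$u_H(f,g)\le\mathbb E[u_H(F,F')\mid E]\longrightarrow\mathbb E[u(F,F')\mid E]\le u(f^+,g^+).$$
Both variables in the supremum defining $\mathcal X_t$ are bounded below. Hence (4.1) gives $u(f^+,g^+)\to u(f,g)$ as $T\to\infty$ and $\eta\to0$. ∎

**Corollary 5.2.** *Let $f_H,g_H$ be admissible with a common constant $C$, and equal to $-\infty$ to the left of a fixed point $a$. Suppose that they satisfy condition (a) of §1.4 with admissible upper semicontinuous functions $f,g$. Then $X_t(f_H,g_H)\lesssim\mathcal X_t(f,g)$.*

*Proof.* For large $K$ define, on $[a,\infty)$,
$$f^{(K)}(x)=\frac1K+\max\Big\{\sup_{x'}\big[f(x')-K|x-x'|\big],\ C(1+|x|)-K(K-x)_+\Big\}.$$
These functions belong to $\mathcal C$ and decrease to $f$ on $[a,\infty)$. For each $K$ we have $f_H\le f^{(K)}$ once $H$ is large: on $[a,K]$ by (a), and beyond $K$ by the growth bound. Define $g^{(K)}$ likewise. Apply Proposition 5.1 to $f^{(K)},g^{(K)}$ and let $K\to\infty$. By (4.1) and upper semicontinuity, $\lim_K\mathcal X_t(f^{(K)},g^{(K)})\le\mathcal X_t(f,g)$. ∎

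### 5.2. Narrow wedges

**Proposition 5.3.** *If $f,g\in\mathcal N$, then $X_t(f,g)\Rightarrow\mathcal X_t(f,g)$.*

*Proof.* Corollary 5.2 gives the upper bound. For the lower bound we prove the following claim.

*Claim. Fix $f\in\mathcal C\cup\mathcal N$. If $X_t(f,g)\gtrsim\mathcal X_t(f,g)$ for all $t>0$ and $g\in\mathcal C$, then the same holds for all $g\in\mathcal N$.*

The claim suffices. Together with Proposition 5.1, it gives the lower bound for $f\in\mathcal C$ and $g\in\mathcal N$. By (4.3), the lower bound then holds for $f\in\mathcal N$ and $g\in\mathcal C$. A second application of the claim gives it for $f,g\in\mathcal N$.

To prove the claim, let $g$ be finite at $x_1<\dots<x_p$. Put $g_K(x)=\max_i\big(g(x_i)-K|x-x_i|\big)$ for $x\ge x_1$, so that $g\le g_K\in\mathcal C$. Fix $t'<t$ and consider the event
$$X_{t'}(f,g_K)>r+\eta,\qquad X_{t'}(f,g_1)\le M .$$
On this event there are $i$ and $x^*$, determined by the rings up to time $\tau_{t'}$, such that
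$$h_{0,t'}(-x^*;f)+g(x_i)>r+\eta,\qquad|x^*-x_i|\le\frac{M-r}{K-1}.$$
By (2.1),
$$X_t(f,g)\ge r+\eta+h_{t',t}(-x_i;\delta_{-x^*})-O(1/H).$$
The last random term uses only later rings. The convergence (3.5) holds along every convergent sequence of starting points, so it is uniform in $x^*$. Let $H\to\infty$ and then $K\to\infty$. Using the hypothesis for $g_K$ and Corollary 5.2 for $g_1$, we get
$$\liminf\mathbb P(X_t(f,g)>r)\ge\Big[\mathbb P(\mathcal X_{t'}(f,g)>r+\eta)-\mathbb P(\mathcal X_{t'}(f,g_1)\ge M)\Big]\,\mathbb P\big((t-t')^{1/3}\mathrm{TW}>-\eta/2\big).$$
Now let $M\to\infty$, $t'\uparrow t$ and $\eta\to0$, in this order, and use the continuity of $\mathcal L$. ∎

The events $\{X_t(f,g)\le r\}$ with $g\in\mathcal N$ determine the joint distribution functions of $h_{0,t}(\cdot;f)$. So for $f\in\mathcal N$, the finite-dimensional distributions of $h_{s,t}(\cdot;f)$ converge to those of the KPZ fixed point started from $f$, at time $t-s$.

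### 5.3. The landscape

Let $\mathcal N_{\mathbb Q}\subset\mathcal N$ consist of the functions with rational support and rational finite values. We use the following result.

**Theorem** (Dauvergne–Zhang [DZ, Theorem 1.2]). *Let $\mathcal K_{s,t}f$ be random upper semicontinuous functions, indexed by rational $s\le t$ and $f\in\mathcal N_{\mathbb Q}$. Suppose that:*

1. *$\mathcal K_{s,t}f$ has the law of the KPZ fixed point started from $f$, at time $t-s$;*
2. *the operators $\mathcal K_{s,t}$ for disjoint intervals $[s,t]$ are independent;*
3. *if $s\le r<t$ and $g\le\mathcal K_{s,r}f$, then $\mathcal K_{r,t}g\le\mathcal K_{s,t}f$;*
4. *$\mathcal K_{s,t}(f+c)=\mathcal K_{s,t}f+c$ for $c\in\mathbb Q$.*

*Then there is a directed landscape $\mathcal L$ such that, almost surely, $\mathcal K_{s,t}f(x)=\sup_{x'}[f(x')+\mathcal L(x',s;x,t)]$ for all rational $s<t$, all $f\in\mathcal N_{\mathbb Q}$ and all $x$.*

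Take a joint subsequential limit in law of the countable family $h_{s,t}(x;f)$, with rational $s<t$, rational $x$ and $f\in\mathcal N_{\mathbb Q}$. Call it $\mathcal K_{s,t}f(x)$, and put $\mathcal K_{s,s}f=f$. By §5.2 each $\mathcal K_{s,t}f$ with $s<t$ extends continuously to $\mathbb R$ and satisfies (1).

Condition (2) holds before the limit, and (4) follows from (2.1). For (3), fix $\eta>0$ and a rational $x$. The case $s=r$ is monotonicity in $f$. For $s<r$ consider the event that $g-\eta<\mathcal K_{s,r}f$ on the support of $g$, while $\mathcal K_{r,t}g(x)>\mathcal K_{s,t}f(x)+2\eta$. This is an open condition on finitely many coordinates. By (2.1) its prelimit version has probability zero for large $H$, so it has probability zero in the limit.

The theorem therefore applies. Along the subsequence, the variables $h_{s,t}(x;\delta_{x'})$ with rational arguments converge jointly to $\mathcal L(x',s;x,t)$.

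### 5.4. Proof of Theorem 1.3

Pass to a further subsequence along which the variables of the theorem converge in $[-\infty,\infty]$, jointly with the family of §5.3. Fix one of them, $h_{s,t}(x;f_H)$. Call its limit $Z$, and put
$$Z^*=\sup_{x'}\big[f(x')+\mathcal L(x',s;x,t)\big].$$
We show that $Z\ge Z^*$ almost surely, and that $Z$ is stochastically dominated by $Z^*$. These facts force $Z=Z^*$ almost surely, which proves the theorem.

*The almost sure lower bound.* Fix $x'$ with $f(x')>-\infty$, and choose $x'_H\to x'$ with $f_H(x'_H)\to f(x')$. For rational $u',u$ and rational times $s<s'<t'<t$, (2.1) gives
$$h_{s,t}(x;f_H)\ge f_H(x_H')+h_{s,s'}(u';\delta_{x_H'})+h_{s',t'}(u;\delta_{u'})+h_{t',t}(x;\delta_u)-O(1/H).$$
The middle term converges to $\mathcal L(u',s';u,t')$. Let $(u',s')\to(x',s)$ and $(u,t')\to(x,t)$, with $|u'-x'|\le s'-s$ and $|u-x|\le t-t'$. By (3.5), the limiting laws of the other two height terms then concentrate at $0$. Hence $Z\ge f(x')+\mathcal L(x',s;x,t)$ almost surely.

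Apply this to a countable set of points $x'$ for which the pairs $(x',f(x'))$ are dense in the finite part of the graph of $f$. We obtain $Z\ge Z^*$.

*The stochastic upper bound.* We may take $s=0$. Put $N=n_t+\lfloor Ax\rfloor$, and let $y'$ start from the step placed at label $0$. By Theorem 1.1 and Lemma 2.2, $y_N(\tau_t)$ has the law of a variable that is at most
$$\max_{n\le N}\big(y^{f_H}_n+\Xi_n+y'_{N-n}(\tau_t)\big).$$
By a union bound, with probability tending to one we have $\Xi_n\le H^{1/2}\big(1+\max(-n,0)/A\big)$ for all $n\le N$. This holds however far away the first particle is. On this event $y_n^{f_H}+\Xi_n\le y_n^{\tilde f_H}+1$, where $\tilde f_H(u)=f_H(u)+H^{-1/2}(1+|u|)$.

By (4.2), it is therefore enough to prove
$$X_t(\delta_{-x},\tilde f_H)=\sup_u\big[h_{0,t}(-u;\delta_{-x})+\tilde f_H(u)\big]\ \lesssim\ \sup_u\big[\mathcal L(-x,0;-u,t)+f(u)\big].\tag{5.2}$$
Indeed, the right side has the law of $Z^*$.

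Split the supremum at $u=-T$. For the part $u\ge-T$, the bound (5.2) follows from Corollary 5.2. The part $u<-T$ is at most
$$\sup_{u\ge0}\big[h_{0,t}(u;\delta_{-x})+(C+2)u\big]+C+1-T .$$
By Lemma 3.3, this tends to $-\infty$ in probability as $T\to\infty$, uniformly in large $H$. This proves (5.2) and Theorem 1.3. ∎

## Appendix A. Brownian last passage

Let $W_1,\dots,W_k$ be independent standard Brownian motions with drifts $\lambda_j$. Their *passage time* over $[0,s]$ is $\max\sum_j(W_j(s_j)-W_j(s_{j-1}))$, taken over $0=s_0\le\dots\le s_k=s$. Let $M(s)$ be standard Hermitian Brownian motion. We use the following known facts.

**(F1)** As a process in $s$, the passage time has the law of $\lambda_{\max}(M(s)+s\operatorname{diag}\lambda)$ [BBO, OC].

**(F2)** Let $M$ have size $n$, and let $D$ be diagonal with a fixed number of nonzero entries $\sqrt n+(b_j+o(1))n^{1/6}$. Then $n^{1/6}(\lambda_{\max}(M(1)+D)-2\sqrt n)\Rightarrow\mathrm{BBP}(1,0,\mathbf b)$ [DF, BV].

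**(F3)** Let $\Lambda_m(s)=\lambda_{\max}(M(s))$ for $M$ of size $m$. As $m\to\infty$, both $\sup_{s\ge 0}(\Lambda_m(s)-2\sqrt{ms})_+/(1+s)$ and, for fixed $s$, $\Lambda_m(s)-2\sqrt{ms}$ tend to zero in probability. This follows from [DV, Proposition 4.3] and (F2).

### A.1. Proof of Lemma 4.1

By translation and scaling, take $t=1$, $a=c=c'=0$ and $a'=-x$. Let $P_n(u,u')$ be the passage time through $n$ driftless lines over $[2un^{-1/3},1+2u'n^{-1/3}]$. By [DOV],
$$\mathcal S_n(u,u')=n^{1/6}\big(P_n(u,u')-2\sqrt n-2(u'-u)n^{1/6}\big)$$
converges in law, locally uniformly, to $\mathcal L(u,0;u',1)$.

Add lines with drifts $\sqrt n+b_jn^{1/6}$ before these $n$ lines, and lines with drifts $\sqrt n+b'_jn^{1/6}$ after them, in reverse order. Let $P$ be the total passage time over $[0,1+2xn^{-1/3}]$. Splitting a path where it enters and leaves the driftless lines gives
$$n^{1/6}\big(P-2\sqrt n-2xn^{1/6}\big)\overset d=\sup_{u\ge0,\ u'\le x}\big[F(u)+\mathcal S_n(u,u')+F'(-u')\big].\tag{A.1}$$
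By (F1), (F2) and Brownian scaling, the left side converges to a $\mathrm{BBP}(1,0,(\mathbf b\cup\mathbf b')+x)$ variable minus $x^2$. Shifting the integration variables in $\mathsf K_\infty$ identifies this law as $\mathrm{BBP}(1,x,\mathbf b\cup\mathbf b')$.

In particular, (A.1) is tight when $F,F'$ are Brownian motions with large drifts. So for every $K$ we have $\mathcal S_n(u,u')\le Z_n-K(|u|+|u'|)$ on $\{u\ge0,\ u'\le x\}$, with $Z_n$ tight. For general $F,F'$, this confines the supremum in (A.1) to a compact set with high probability, uniformly in $n$. The right side therefore converges to $\mathcal X_1(F,F')$. ∎

### A.2. Proof of Lemma 4.2

We follow the scheme of [Vi], which rests on an inversion formula of Dieker and Warren [DW]. Take $a=0$.

*Step 1: signed mixtures.* For $\xi_1\le\dots\le\xi_k$, let $Y^\xi(s)$ be the maximum over $j$ of $\xi_j$ plus the passage time through the driftless lines $W_j,\dots,W_k$ over $[0,s]$. Let $\mathrm{Dy}_\lambda$ be the law of the process $\lambda_{\max}(M(s)+\operatorname{diag}\lambda)$.

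Warren [Wa] constructed interlacing reflected Brownian motions, started from the origin, with the following properties. The top row is Dyson Brownian motion. Given the top row at time $1$, the pattern at that time is uniform. The largest entries of the rows evolve as passage times. Conditioning on the top row at time $1$ gives, for almost every $\lambda_1<\dots<\lambda_k$,
$$\operatorname{vol}(\mathrm{GT}_\lambda)\,\mathrm{Dy}_\lambda=\int_{\mathrm{GT}_\lambda}\mathrm{Law}(Y^{\xi}).$$
Here $\mathrm{GT}_\lambda$ is the polytope of interlacing patterns with top row $\lambda$, and $\xi_j$ is the largest entry of row $j$.

Row $k-1$ ranges over $\prod_j[\lambda_j,\lambda_{j+1}]$. Applying $-\partial_{\lambda_1},\dots,-\partial_{\lambda_{k-1}}$ in turn fixes this row at $(\lambda_1,\dots,\lambda_{k-1})$. Repeat this for the lower rows. With $\mathcal D=\partial_1^{k-1}\partial_2^{k-2}\cdots\partial_{k-1}$, the operator $(-1)^{\binom k2}\mathcal D$ thus maps the right side to $\mathrm{Law}(Y^\lambda)$. Integrating by parts, for every smooth probability density $\phi$ with compact support in $\{\xi_1<\dots<\xi_k\}$ we get
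$$\int\phi(\xi)\,\mathrm{Law}(Y^\xi)\,d\xi=\int(\mathcal D\phi)(\lambda)\operatorname{vol}(\mathrm{GT}_\lambda)\,\mathrm{Dy}_\lambda\,d\lambda .$$

The process $xM(1/x)$ is again a Hermitian Brownian motion. By (F1), the map $Z\mapsto\sqrt2\,(xZ(1/x)-\nu)$ therefore sends $\mathrm{Dy}_\lambda$ to the law of an edge process. Consequently, if $\xi$ has density $\phi$, then
$$Y(x)=\sqrt2\,\big(xY^\xi(1/x)-\nu\big)$$
has property (1), for any $\nu\in\mathbb R$.

*Step 2: the choice of $\xi$.* Let $D=\{x_1<\dots<x_p\}$ and $d_i=f(x_i)/\sqrt2$. For large $\nu$ put
$$m_i=\lceil(\nu+d_i)^2/x_i\rceil,\qquad\zeta_i=\sqrt{m_i/x_i}.$$
Both sequences decrease in $i$ and tend to infinity with $\nu$. Take $k=m_1$, and set $\xi_j=-\zeta_i$ when $m_{i+1}<k-j+1\le m_i$, with $m_{p+1}=0$. Then
$$Y(x)/\sqrt2=\max_i\big(\Lambda_{m_i}(x)-\zeta_ix\big)-\nu .$$
Here $\Lambda_m(x)$ is $x$ times the passage time through the last $m$ lines over $[0,1/x]$. By (F1) and time inversion, it has the law described in (F3). Moreover, as $\nu\to\infty$,
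$$2\sqrt{m_ix}-\zeta_ix-\nu=d_i+o(1)-\zeta_i(\sqrt x-\sqrt{x_i})^2 .$$
By (F3), with probability tending to one we have $Y(x_i)\ge f(x_i)-o(1)$ for all $i$, and
$$Y(x)\le\max_i\big[f(x_i)-\sqrt2\,\zeta_i(\sqrt x-\sqrt{x_i})^2\big]+o(1)(1+x)\qquad\text{for all }x\ge0.$$
The function $f$ is continuous and bounded below by a linear function. Since $\zeta_i\to\infty$, the right side is at most $f+\eta$ for large $\nu$.

Finally, replace $\xi$ by a random vector with a smooth density as in Step 1, supported within distance $o(1)$ of $\xi$. This changes $Y(x)$ by $o(1)x$, so both bounds are preserved. ∎
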